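\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{times}
\usepackage{a4wide}

\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \PP {\mathbb P}
\def \cE {\mathcal E}
\def \cG {\mathcal G}
\def \cK {\mathcal K}
\def \cL {\mathcal L}
\def \eps {\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Linear-size sparsifiers for Sobolev seminorms \\ on weighted graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-50pt}

\begin{abstract}
Let $2 < p < \infty$ and consider a weighted graph on $n$ vertices. How many edges must be kept, with new weights, in order to preserve the $p$-energy of every function up to a factor of $1 \pm \eps$? For $p \leq 2$ the theorem of Batson, Spielman and Srivastava shows that $O(n/\eps^2)$ edges suffice. Naor asked whether $O(n)$ edges, and perhaps even $O(n/\eps^2)$ edges, suffice when $p > 2$. We prove that $C_p \, n/\eps^p$ edges always suffice, and that this is optimal up to the constant $C_p$. The main step is an entropy bound for Lipschitz maps into $\ell_p$. It is proved by passing to a tree with radial weights.
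\end{abstract}

\section{Introduction}
\label{sec1}

Consider a finite graph with vertex set $V$ and edge set $E$, and write $n = |V|$. Each edge $e \in E$ carries a weight $w_e \geq 0$, and edges of weight zero are regarded as absent. Given an exponent $p$, the $p$-energy of a function $x: V \rightarrow \RR$ is
$$ \cE_w(x) = \sum_{e = \{u,v\} \in E} w_e \, |x(u) - x(v)|^p, $$
which is the $p^{th}$ power of its weighted $\dot{W}^{1,p}$-seminorm. A second system of weights $\tilde{w}: E \rightarrow [0, \infty)$ is an {\it $\eps$-sparsifier} of $w$ if
\begin{equation} (1 - \eps) \, \cE_w(x) \leq \cE_{\tilde{w}}(x) \leq (1 + \eps) \, \cE_w(x) \qquad \text{for all } x: V \rightarrow \RR, \label{eq_sparse} \end{equation}
and $\tilde{w}_e = 0$ whenever $w_e = 0$. Its {\it size} is the number of edges with $\tilde{w}_e > 0$. We determine the smallest size that can be guaranteed when $p > 2$.

\begin{theorem} Let $2 < p < \infty$, let $0 < \eps \leq 1/2$ and let $n \geq 2$.
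\begin{enumerate}
\item Every weighted graph on $n$ vertices has an $\eps$-sparsifier of size at most $C_p \, n / \eps^p$, where $C_p$ depends only on $p$.
\item Every $\eps$-sparsifier of the complete graph on $n$ vertices with unit weights has size at least
$$ \frac{n}{2} \cdot \min \left \{ \frac{n-1}{4}, \left( \frac{p}{16 \eps} \right)^p \right \}. $$
\end{enumerate}
Thus the optimal size has the order of magnitude $\min \{ n^2, n / \eps^p \}$, up to factors depending only on $p$.
\label{thm_main}
\end{theorem}

When $p = 2$, Batson, Spielman and Srivastava \cite{BSS} constructed sparsifiers of size $O(n/\eps^2)$, and the same sparsifiers serve for all $p < 2$. In his Bourbaki lecture on their work, Naor \cite{N} asked whether for $p > 2$ every weighted graph has a sparsifier with $O(n)$ edges and distortion depending only on $p$. He also asked whether the distortion could be $1 + \eps$, and whether the size could be $O(n/\eps^2)$. By Theorem \ref{thm_main}, the first two answers are affirmative and the third is negative, for every $p > 2$.

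\medskip An observation of Klartag recorded in \cite{N} settles the case of product weights $w_{\{u,v\}} = \lambda_u \lambda_v$, with constant distortion. For general weights one may regard the gradients as a subspace of $\ell_p$ of dimension less than $n$. The theorem of Bourgain, Lindenstrauss and Milman \cite{BLM} then gives size $O(n^{p/2} \log n)$ for fixed $\eps$, and Schechtman \cite{S} removed the logarithm for even $p$. The exponent $p/2$ cannot be improved for general subspaces. For related algorithmic results, see \cite{ABKS, JLLS}. We are not aware of an earlier bound that is linear in $n$ for general weights and some $p > 2$, even with constant distortion.

\medskip We deduce the first part of Theorem \ref{thm_main} from a statement about metric spaces. Let $(V,d)$ be a metric space with $n$ points. We consider $1$-Lipschitz maps $X: V \rightarrow \ell_p^J$, where the dimension $J$ is finite but otherwise arbitrary. For distinct $u,v \in V$ put
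$$ \Phi_X(u,v) = \frac{\| X(u) - X(v) \|_p^p}{d(u,v)^p} \in [0,1]. $$

\begin{theorem} Let $2 < p < \infty$, let $0 < \eps \leq 1$, and let $\mu$ be a probability measure on the pairs of distinct points of $V$. Then the family of all functions $\Phi_X$ may be covered by at most
$$ \exp \left( C_p \, n / \eps^p \right) $$
balls of radius $\eps$ in $L^1(\mu)$, where $C_p$ depends only on $p$.
\label{thm_entropy}
\end{theorem}

In other words, for fixed $\eps$ a bounded number of bits per point describes most of the distances, whatever the dimension and the metric.

\medskip The plan of the proof has some resemblance to the work of Fefferman and Klartag \cite{FK} on Sobolev extension on radially-symmetric trees. They replace a function by its increments along the tree and rebuild it level by level. The weights used in rebuilding it are left free, subject to depending only on the level. The required estimate then becomes a one-dimensional inequality of Hardy type, and the weights are chosen at the end in terms of $p$. Our space has neither a tree structure nor symmetries, so we first construct a tree on which all of the relevant bounds are radial. The free weights are the accuracies with which the increments at the various levels are recorded. Our one-dimensional problem is easier than that of \cite{FK}, because we may also choose the branching number of the tree.

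\medskip Several ingredients are borrowed. The tree is a variant of the hierarchies of Thorup and Zwick \cite{TZ}, and trees were used to encode point sets by Indyk and Wagner \cite{IW}. The random rescaling of coordinates is a form of precision sampling \cite{AKO}, and the hash tables are related to those in \cite{CCF}. Edges are removed by the partial coloring method of Gluskin \cite{Gl} and Giannopoulos \cite{Gi}, which Reis and Rothvoss \cite{RR} applied to sparsification for $p=2$.

\medskip Section \ref{sec2} constructs the tree and Section \ref{sec3} solves the one-dimensional problem. Theorem \ref{thm_entropy} is proved in Section \ref{sec4}, and Theorem \ref{thm_main} in Section \ref{sec5}. From now on $p > 2$ is fixed. The letters $C, C_0, C_1, \ldots$ stand for positive constants depending only on $p$, and the value of $C$ may change from line to line.

\section{Ancestral and non-ancestral links}
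\label{sec2}

Fix a metric space $(V,d)$ with $n$ points and an integer $A \geq 2$, to be specified in Section \ref{sec3}. For $W \subseteq V$ and $u \in W$, let $B_W(u)$ consist of the $\min \{A, |W| \}$ points of $W$ nearest to $u$, with ties broken arbitrarily. Note that $u \in B_W(u)$. Two points $u, v \in W$ are {\it close in $W$} if $v \in B_W(u)$ or $u \in B_W(v)$.

\begin{lemma} If $|W| > A$, then there exist $W' \subseteq W$ with $|W'| \leq |W|/A$ and a map $\pi: W \rightarrow W'$ such that for all $u,v \in W$ that are not close in $W$,
$$ d(u, \pi u) \leq 2 d(u,v), \qquad d(v, \pi v) \leq 2 d(u,v), \qquad d(\pi u, \pi v) \leq 5 d(u,v). $$
\label{lem_net}
\end{lemma}

\begin{proof} Set $\rho(u) = \max \{ d(u,v) \, ; \, v \in B_W(u) \}$. Go through the points of $W$ in order of increasing $\rho$, and put $u$ in $W'$ if $B_W(u)$ is disjoint from $B_W(u')$ for all previously selected $u'$. The selected sets are disjoint and have $A$ points each, so $|W'| \leq |W|/A$.

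For $u \in W'$ set $\pi u = u$. For any other $u$ there is a point $\pi u \in W'$ with $\rho(\pi u) \leq \rho(u)$ and $B_W(u) \cap B_W(\pi u) \neq \emptyset$. In both cases $d(u, \pi u) \leq 2 \rho(u)$. If $u$ and $v$ are not close, then $d(u,v) \geq \max \{ \rho(u), \rho(v) \}$, and the three inequalities follow.
\end{proof}

Starting from $V_0 = V$, apply Lemma \ref{lem_net} repeatedly to obtain sets $V_0 \supseteq V_1 \supseteq \ldots \supseteq V_N$ and maps $\pi_k: V_k \rightarrow V_{k+1}$, stopping when $|V_N| \leq A$. Any two points of $V_N$ are close in $V_N$. We regard $V_k$ as the set of vertices of height $k$ in a tree, with $\pi_k$ as the parent map and with a root placed above $V_N$.

\medskip A {\it link of height $k$} is an ordered pair $a = (u,v)$ of distinct points of $V_k$ such that either $v = \pi_k u$, in which case the link is {\it ancestral}, or $v \in B_{V_k}(u)$. Links of different heights are considered different. The set $\cL_k$ of links of height $k$ satisfies
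\begin{equation} |\cL_k| \leq A |V_k| \leq A^{1-k} n. \label{eq_links} \end{equation}
For a $1$-Lipschitz map $X: V \rightarrow \ell_p^J$ and a link $a = (u,v)$ we define the normalized increment
$$ \xi_a = \frac{X(u) - X(v)}{d(u,v)}, \qquad \text{so that} \qquad \| \xi_a \|_p \leq 1. $$
Every difference of values of $X$ is a linear combination of these increments, with bounds that depend only on the height.

\begin{proposition} Let $u,v \in V$ be distinct. Then there exist an integer $\kappa \geq 0$, sets $P_k \subseteq \cL_k$ with $|P_k| \leq 2$ that are empty for $k > \kappa$, and coefficients $c_a$ with
$$ |c_a| \leq 2 \cdot 5^k \qquad (a \in P_k), $$
such that the following holds. For every $1$-Lipschitz map $X$, the vectors
$$ z_k = \sum_{\ell \geq k} \sum_{a \in P_\ell} c_a \xi_a $$
satisfy $z_0 = (X(u) - X(v)) / d(u,v)$ and $\| z_k \|_p \leq 5^k$ for all $k$.
\label{prop_path}
\end{proposition}

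\begin{proof} Set $u_0 = u, v_0 = v$ and $u_{k+1} = \pi_k u_k, v_{k+1} = \pi_k v_k$. Let $\kappa$ be the first $k$ for which $u_k$ and $v_k$ are close in $V_k$. By Lemma \ref{lem_net}, we have $d(u_k, v_k) \leq 5^k d(u,v)$ for $k \leq \kappa$, while for $k < \kappa$,
$$ \max \{ d(u_k, u_{k+1}), d(v_k, v_{k+1}) \} \leq 2 \cdot 5^k d(u,v). $$
For $k < \kappa$ let $P_k$ consist of the ancestral links $(u_k, u_{k+1})$ and $(v_k, v_{k+1})$, omitting a pair whose two points coincide. If $u_\kappa \neq v_\kappa$, let $P_\kappa$ consist of a single link joining these two points. Otherwise let $P_\kappa$ be empty.

The links just listed form a path from $u$ to $v$. Let $c_a$ be the length of $a$ divided by $d(u,v)$, with a sign according to the orientation of $a$ in this path. Telescoping gives $z_k = (X(u_k) - X(v_k))/d(u,v)$ for $k \leq \kappa$, and the proposition follows.
\end{proof}

\section{One-dimensional analysis}
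\label{sec3}

We look at a single coordinate along the path from Proposition \ref{prop_path}. The increments $z_k - z_{k+1}$ will be known only approximately, and we rebuild $z_k$ by descending the tree. Small values are discarded on the way, so that only few coordinates are carried from one height to the next. The resulting error is governed by a Hardy operator.

\begin{lemma} Let $\beta_0, \beta_1, \ldots > 0$ and assume that the sums
$$ h_k = \sum_{\ell \geq k} 3^{\ell - k} \beta_\ell $$
are finite. Let $z_k, \Delta_k \in \RR$ vanish for $k > \kappa$ and satisfy $|\Delta_k - (z_k - z_{k+1})| \leq \beta_k$. Set $y_k = 0$ for $k > \kappa$, and for $k = \kappa, \ldots, 0$ set
\begin{equation} y_k = \left \{ \begin{array}{cl} y_{k+1} + \Delta_k & \text{if } |y_{k+1} + \Delta_k| > 2 h_k \\ 0 & \text{otherwise.} \end{array} \right. \label{eq_rec} \end{equation}
Then $|y_k - z_k| \leq 3 h_k$ for all $k$. Moreover, $|z_k| \geq h_k$ whenever $y_k \neq 0$.
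\label{lem_hardy}
\end{lemma}

\begin{proof} We argue by descending induction, the case $k > \kappa$ being trivial. By the induction hypothesis,
$$ |y_{k+1} + \Delta_k - z_k| \leq 3 h_{k+1} + \beta_k = h_k. $$
In the first case of (\ref{eq_rec}) this gives $|y_k - z_k| \leq h_k$ and $|z_k| \geq h_k$. In the second case it gives $|z_k| \leq 3 h_k$.
\end{proof}

Suppose that the increments $\xi_a$ of height $k$ are recorded with an accuracy proportional to $\delta_k$, where the radial weights $\delta_k > 0$ are at our disposal. Then $\beta_k$ is proportional to $5^k \delta_k$, and the final error $h_0$ is proportional to $\sum_k 15^k \delta_k$. On the other hand, a unit vector in $\ell_p$ may have $\delta_k^{-p}$ coordinates of size $\delta_k$. In view of (\ref{eq_links}), the total cost per point should therefore be proportional to $\sum_k A^{-k} \delta_k^{-p}$.

\medskip Constant weights make the first sum diverge, and weights that decay too quickly make the second one diverge. To balance them, write $t_k = 15^k \delta_k$ and $W_k = (15^p / A)^k$. By the H\"older inequality,
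$$ \left( \sum_k W_k^{1/(p+1)} \right)^{p+1} \leq \left( \sum_k W_k t_k^{-p} \right) \left( \sum_k t_k \right)^p, $$
with equality when $t_k$ is proportional to $W_k^{1/(p+1)}$. This resembles the rule of \cite{FK}, where level $k$ receives a share proportional to $W_k^{-1/(p-1)}$, with $p$ replaced by $-p$. For $A = (4/3) \cdot 20^p$ it gives $t_k = (3/4)^k$. Accordingly we fix
$$ A = \left \lceil \frac{4}{3} \cdot 20^p \right \rceil \qquad \text{and} \qquad \delta_k = 20^{-k}. $$
Two consequences of this choice will be used. First, by (\ref{eq_links}),
\begin{equation} \sum_{k} (k+1) \, |\cL_k| \, \delta_k^{-p} \leq A n \sum_{k \geq 0} (k+1) (3/4)^k = 16 A n. \label{eq_cost} \end{equation}
Second, for any $\eta > 0$,
\begin{equation} \text{if} \quad \beta_k = 4 \cdot 5^k \eta \delta_k, \qquad \text{then} \quad h_k = 16 \eta \cdot 4^{-k}. \label{eq_h} \end{equation}

\section{Encoding a Lipschitz map}
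\label{sec4}

We associate with each link two random messages. A coarse message locates the large coordinates of the increment. A fine message gives their values, unbiased up to $O(\eps)$ but corrupted by Gaussian noise of constant order. The noise is what keeps logarithmic factors out of the final bound.

\medskip Fix an integer $r > p/(p-2)$, and assume that $0 < \eps \leq 100^{-r}$. Let $k_0 \geq 1$ be the least integer with $4^{-k_0} \leq \eps$, and set
$$ s = \eps^{-2}, \qquad \eta = \eps^{1/r} \in [\eps, 1/100], \qquad b_k = \lceil 30 p \rceil \cdot \max \{ k, k_0 \}. $$
The numbers $m_k = 2 \eps^{-p-2} 20^{p(k+1)}$ satisfy $m_k \leq 2 \cdot 4^{(p+2)k} 400^{pk} \leq 2^{14 p k}$ for $k \geq k_0$. Therefore
\begin{equation} m_k^2 \, 2^{-b_k} \leq 4^{-k} \qquad \qquad (k \geq k_0). \label{eq_mk} \end{equation}

Let $\Pi$ be a Poisson process on $\{1,\ldots,J\} \times (0, \infty)$ whose intensity is the product of the counting measure and $s \, p \, t^{-p-1} dt$. For $\xi \in \RR^J$ and $i = (j,t) \in \Pi$ define $\xi^*(i) = t \xi_j$. The map $\xi \mapsto \xi^*$ is linear. By scaling, the non-zero values of $|\xi^*|$ form a Poisson process on $(0,\infty)$ with intensity
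\begin{equation} s \, \| \xi \|_p^p \cdot p \, t^{-p-1} dt. \label{eq_intensity} \end{equation}
In particular, for $\theta > 0$ and $0 \leq \gamma < p$,
\begin{equation} \EE \sum_{i \, ; \, |\xi^*(i)| \geq \theta} |\xi^*(i)|^\gamma = \frac{p}{p - \gamma} \cdot s \, \| \xi \|_p^p \, \theta^{\gamma - p}. \label{eq_moment} \end{equation}
We also use two standard formulas \cite{K}. The variance of $\sum_i \phi(i)$ equals $\EE \sum_i \phi(i)^2$, and $\EE \sum_{i \neq i'} \phi(i) \phi(i') = ( \EE \sum_i \phi(i) )^2$.

\medskip Give each point $i \in \Pi$ an independent infinite string of fair bits. Its {\it name at height $k$}, denoted $\nu_k(i)$, consists of the first $b_k$ bits. For $k \leq k_0$ these names coincide, and we denote them by $\nu(i)$. Given a $1$-Lipschitz map $X$, the messages of a link $a \in \cL_k$ are as follows.

\begin{enumerate}
\item Let $Q_a(i)$ be the integer obtained by rounding $\xi_a^*(i) / (\eta \delta_k)$ towards zero. The {\it coarse message} $M_a$ is the finite unordered list of the pairs $(\nu_k(i), Q_a(i))$ with $Q_a(i) \neq 0$.
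\item The {\it fine message} is sent only if $k < k_0$. Let $\xi_a^\circ(i)$ equal $\xi_a^*(i)$ if $|\xi_a^*(i)| \geq \eps \delta_k$, and zero otherwise. The message is the table
$$ F_a(\nu) = S_a(\nu) + \delta_k g_{a, \nu}, \qquad S_a(\nu) = \sum_{i \, ; \, \nu(i) = \nu} \xi_a^\circ(i), $$
indexed by $\nu \in \{0,1\}^{b_{k_0}}$. Here the $g_{a,\nu}$ are independent standard Gaussians, independent of everything else.
\end{enumerate}
Write $M$ and $F$ for the collections of all coarse and all fine messages. We denote Shannon entropy by $H$ and mutual information by $I$, and refer to \cite{CT} for their basic properties.

\begin{lemma} Let $X$ be a random $1$-Lipschitz map taking finitely many values, independent of $\Pi$, the names and the Gaussians. Then
$$ I(X ; M, F) \leq C n / \eps^p. $$
\label{lem_info}
\end{lemma}

\begin{proof} By the chain rule, $I(X; M,F) \leq H(M) + I(X; F \, | \, M)$.

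Encode each entry of $M_a$ by a flag bit, the $b_k$ bits of the name, a sign bit and $|Q_a(i)|$ bits in unary. End the list with one more bit. This is a prefix code. By (\ref{eq_moment}) with $\gamma = 0$ and $\gamma = 1$, its expected length is at most $1 + (b_k + 4) s (\eta \delta_k)^{-p}$. Since $b_k \leq C k_0 (k+1)$, it follows from (\ref{eq_cost}) that
$$ H(M) \leq C n k_0 \, s \, \eta^{-p} \leq C n \, \eps^{-2-p/r} \log (1/\eps) \leq C n / \eps^p. $$
In the last step we used that $2 + p/r < p$.

Conditionally on $X$, $\Pi$ and the names, the message $M$ is determined and $F$ is a Gaussian vector with mean $(S_a)$. Mutual information is at most the average relative entropy with respect to any fixed reference measure. Taking as reference the law of the noise alone, we get
\begin{equation} I(X; F \, | \, M) \leq \sum_{k < k_0} \sum_{a \in \cL_k} \frac{\EE \| S_a \|_2^2}{2 \delta_k^2}. \label{eq_kl} \end{equation}
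Two distinct points of $\Pi$ have the same name with probability $2^{-b_{k_0}}$. Hence, conditionally on $X$,
$$ \EE \| S_a \|_2^2 \leq \EE \sum_i \xi_a^\circ(i)^2 + 2^{-b_{k_0}} \Big( \EE \sum_i |\xi_a^\circ(i)| \Big)^2 \leq \frac{p}{p-2} \, s \, (\eps \delta_k)^{2-p} + 2^{-b_{k_0}} m_{k_0}^2, $$
by (\ref{eq_moment}). The last term is at most one by (\ref{eq_mk}). Thus each summand in (\ref{eq_kl}) is at most $C \eps^{-p} \delta_k^{-p}$, and (\ref{eq_cost}) completes the proof.
\end{proof}

\begin{proposition} For any distinct $u,v \in V$ there is a measurable function of $(M,F)$, denoted by $\hat{\Phi}(u,v)$, such that for every $1$-Lipschitz map $X$,
$$ \EE \left| \hat{\Phi}(u,v) - \Phi_X(u,v) \right| \leq C_1 \eps. $$
\label{prop_decode}
\end{proposition}

\begin{proof} Let $\kappa, P_k, c_a$ and $z_k$ be as in Proposition \ref{prop_path}. Thus $\Phi_X(u,v) = \| z_0 \|_p^p$, and the sets $P_k$ and the coefficients $c_a$ do not depend on $X$.

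\medskip {\it Step 1. The coarse approximation.} For $i \in \Pi$ set $\Delta_k(i) = \eta \delta_k \sum_{a \in P_k} c_a Q_a(i)$. This number differs from $z_k^*(i) - z_{k+1}^*(i)$ by at most $4 \cdot 5^k \eta \delta_k$. Define $y_k(i)$ by the recursion (\ref{eq_rec}), with $h_k$ as in (\ref{eq_h}). By Lemma \ref{lem_hardy},
\begin{equation} |y_k(i) - z_k^*(i)| \leq 48 \eta \, 4^{-k}, \qquad \text{and} \qquad |z_k^*(i)| \geq 16 \eta \, 4^{-k} \ \text{ if } y_k(i) \neq 0. \label{eq_coarse} \end{equation}

\medskip {\it Step 2. The names are distinct.} Let $\Pi_k$ be the set of all $i \in \Pi$ such that for some $\ell \leq k$,
$$ |z_{\ell+1}^*(i)| \geq \eps \, 4^{-\ell} \qquad \text{or} \qquad \max_{a \in P_\ell} |\xi_a^*(i)| \geq \eps \delta_\ell. $$
This is the part of $\Pi$ that lies in a deterministic region. By (\ref{eq_moment}) and Proposition \ref{prop_path},
$$ \EE |\Pi_k| \leq \sum_{\ell \leq k} \eps^{-p-2} \, 20^{p \ell} (5^p + 2) \leq m_k. $$
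The expected number of unordered pairs in $\Pi_k$ is therefore at most $m_k^2/2$. Let $\cG$ be the event that $\nu_k$ is injective on $\Pi_k$ for all $k \geq k_0$. By (\ref{eq_mk}),
\begin{equation} 1 - \PP(\cG) \leq \frac{1}{2} \sum_{k \geq k_0} 4^{-k} \leq \eps. \label{eq_good} \end{equation}
On $\cG$ the map $\nu_k$ is injective on $\Pi_k$ also for $k < k_0$, since then $\nu_k = \nu_{k_0}$ and $\Pi_k \subseteq \Pi_{k_0}$.

We may run the recursion (\ref{eq_rec}) using $M$ alone, with names in place of points. To pass from height $k+1$ to height $k$, shorten the names in the current list to $b_k$ bits and append the lists $M_a$, $a \in P_k$, with values multiplied by $\eta \delta_k c_a$. Then add up the values having the same name, and discard the sums of absolute value at most $2 h_k$.

By (\ref{eq_coarse}) and the inequality $\eta \geq \eps$, the supports of $y_{k+1}$ and of $Q_a$ for $a \in P_k$ lie in $\Pi_k$. Hence so does the support of $y_k$. By descending induction, on $\cG$ the list obtained at height $k$ is exactly
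$$ \{ (\nu_k(i), y_k(i)) \, ; \, y_k(i) \neq 0 \}. $$

\medskip {\it Step 3. The fine approximation.} Abbreviate $\zeta_i = z_0^*(i)$ and set
$$ U = \{ i \, ; \, 1 \leq |y_0(i)| \leq 2 \}, \qquad U' = \{ i \, ; \, |\zeta_i| \geq 1/2 \}. $$
Since $48 \eta \leq 1/2$, we have $U \subseteq U'$ and $|\zeta_i| \leq 3$ on $U$. By (\ref{eq_moment}), $\EE |U'| \leq 2^p s$. Define
$$ \zeta_i' = y_{k_0}(i) + \sum_{k < k_0} \sum_{a \in P_k} c_a \xi_a^\circ(i). $$
From (\ref{eq_coarse}) and the choice of $k_0$,
\begin{equation} |\zeta_i' - \zeta_i| \leq 48 \eta \, 4^{-k_0} + \sum_{k \geq 0} 4 \cdot 5^k \eps \delta_k \leq 7 \eps. \label{eq_fine} \end{equation}
The set $U$ and the supports of $y_{k_0}$ and of all the $\xi_a^\circ$ appearing here are contained in $\Pi_{k_0}$. Consequently, on $\cG$ we can read the names of the points $i \in U$ from the list at height zero. For each of them we can then compute from the messages the number
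$$ y_{k_0}(i) + \sum_{k < k_0} \sum_{a \in P_k} c_a F_a(\nu(i)) = \zeta_i' + \gamma_i, \qquad \text{where} \quad \gamma_i = \sum_{k < k_0} \sum_{a \in P_k} c_a \delta_k g_{a, \nu(i)}. $$
Condition on $\Pi$ and the names, and assume that $\cG$ holds. Then the $\gamma_i$, $i \in U$, are independent centered Gaussians. Their common variance
$$ \tau^2 = \sum_{k < k_0} \sum_{a \in P_k} c_a^2 \delta_k^2 \leq 9 $$
does not depend on $X$.

\medskip {\it Step 4. The estimator.} Consider the even polynomial
$$ \varphi(t) = (t^2 - 1)^r (4 - t^2)^r, \qquad \text{and set} \qquad \alpha = \int_1^2 \varphi(t) \, p \, t^{-p-1} dt > 0. $$
We remove the bias caused by the noise in the classical way. With $g, g'$ independent standard Gaussians, let $\varphi_\tau(t) = \EE \varphi(t + \sqrt{-1} \, \tau g)$. This is a real polynomial with coefficients bounded by $C$. The law of $g' + \sqrt{-1} \, g$ is rotation-invariant, and hence $\EE \varphi_\tau(t + \tau g') = \varphi(t)$.

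We define $\hat{\Phi}(u,v)$ to be the point of $[0,1]$ nearest to
$$ \frac{1}{\alpha s} \sum_{i \in U} \varphi_\tau(\zeta_i' + \gamma_i). $$
More precisely, we apply to the messages the procedure of Steps 2 and 3, which yields this value on $\cG$ and some value in $[0,1]$ otherwise.

There are four sources of error. First, by conditional independence and $|\zeta_i'| \leq 4$,
$$ \EE \Big[ 1_{\cG} \Big| \sum_{i \in U} \big( \varphi_\tau(\zeta_i' + \gamma_i) - \varphi(\zeta_i') \big) \Big| \Big] \leq C \, \EE |U|^{1/2} \leq C \sqrt{s}. $$
Second, by (\ref{eq_fine}),
$$ \EE \sum_{i \in U} |\varphi(\zeta_i') - \varphi(\zeta_i)| \leq C \eps s. $$
Third, compare $U$ with $U'' = \{ i \, ; \, 1 \leq |\zeta_i| \leq 2 \} \subseteq U'$. If $i$ belongs to exactly one of $U$ and $U''$, then by (\ref{eq_coarse}) the number $|\zeta_i|$ is within $48 \eta$ of $1$ or of $2$. Since $\varphi$ vanishes to order $r$ at these points, $|\varphi(\zeta_i)| \leq C \eta^r = C \eps$. Thus
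$$ \EE \Big| \sum_{i \in U} \varphi(\zeta_i) - \sum_{i \in U''} \varphi(\zeta_i) \Big| \leq C \eps s. $$
Fourth, by (\ref{eq_intensity}) the sum $\sum_{i \in U''} \varphi(\zeta_i)$ has mean $\alpha s \| z_0 \|_p^p$ and variance at most $C s$.

Adding these four estimates, and using (\ref{eq_good}) outside $\cG$, we obtain
$$ \EE \left| \hat{\Phi}(u,v) - \Phi_X(u,v) \right| \leq \frac{C (\sqrt{s} + \eps s)}{\alpha s} + \eps \leq C_1 \eps. \qedhere $$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_entropy}] Assume first that $\eps \leq 100^{-r}$. Let $X_1,\ldots,X_L$ be $1$-Lipschitz maps such that the functions $\Phi_{X_1},\ldots,\Phi_{X_L}$ are at mutual distances greater than $4 C_1 \eps$ in $L^1(\mu)$. By adding zero coordinates we may assume that all the maps take values in the same $\ell_p^J$. Let $X$ be chosen uniformly among them.

By Proposition \ref{prop_decode} and the Markov inequality, with probability at least $1/2$ we have $\| \hat{\Phi} - \Phi_X \|_{L^1(\mu)} \leq 2 C_1 \eps$. In this case $X$ is identified from the messages by choosing the $\Phi_{X_j}$ nearest to $\hat{\Phi}$. Fano's inequality \cite{CT} and Lemma \ref{lem_info} give
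$$ \frac{1}{2} \log L \leq I(X; M,F) + \log 2 \leq C n / \eps^p. $$
A maximal separated family therefore yields a cover by $\exp(C n / \eps^p)$ balls of radius $4 C_1 \eps$. For general $\eps \in (0,1]$, apply this with $\eps \cdot \min \{ 100^{-r}, 1/(4 C_1) \}$ in place of $\eps$.
\end{proof}

\section{Removing edges}
\label{sec5}

The next lemma converts a covering estimate into a partial coloring. The idea of maximizing a random linear functional is due to Eldan and Singh \cite{ES}.

\begin{lemma} Let $D \subseteq \RR^m$ be a compact, convex, centrally-symmetric set that is covered by at most $e^{L m}$ balls of radius $\rho m$ in the $\ell_1$-norm, where $L, \rho > 0$. Then there exists $\sigma \in [-1,1]^m$, with at least $m/4$ coordinates equal to $-1$, such that
$$ |\langle \sigma, Z \rangle| \leq 30 e^{2L} \rho m \qquad \text{for all } Z \in D. $$
\label{lem_color}
\end{lemma}

\begin{proof} Set $t = 30 e^{2L} \rho$ and $P = \{ \sigma \in \RR^m \, ; \, \langle \sigma, Z \rangle \leq t m \text{ for all } Z \in D \}$. By the bipolar theorem, the polar of $P$ is $D / (tm)$.

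Given $g \in [-1,1]^m$, let $\sigma$ maximize $\langle g, \cdot \rangle$ over $P \cap [-1,1]^m$. Both sets contain the origin in their interior, so the normal cone of the intersection at $\sigma$ is the sum of the two normal cones \cite[Corollary 23.8.1]{R}. Thus $g = y + y'$, where $\sigma$ maximizes $\langle y, \cdot \rangle$ over $P$ and maximizes $\langle y', \cdot \rangle$ over the cube. It follows that
$$ \sup_P \langle y, \cdot \rangle = \langle g, \sigma \rangle - \| y' \|_1 \leq m, $$
and hence $y \in D/t$. Moreover, $y'$ vanishes on the set $T = \{ e \, ; \, |\sigma_e| < 1 \}$. Therefore the restriction of $g$ to $T$ lies in the coordinate projection of $D/t$ onto $\RR^T$.

Now let $g$ be uniformly distributed in the cube, and fix a set $T$ with $|T| = f \geq m/2$. The projection of $D/t$ onto $\RR^T$ has volume at most $e^{Lm} (2 \rho m / t)^f / f!$. The probability that it contains the restriction of $g$ is thus at most
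$$ e^{Lm} \left( \frac{e \rho m}{t f} \right)^f \leq e^{Lm} \left( \frac{2 e \rho}{t} \right)^{m/2} = \left( \frac{e}{15} \right)^{m/2} < 2^{-m}. $$
By the union bound over $T$, there is a $g$ for which more than $m/2$ coordinates of $\sigma$ equal $\pm 1$. One of $\sigma$ and $-\sigma$ is as required.
\end{proof}

\begin{proposition} Consider a connected graph with $n$ vertices, $m \geq n$ edges and positive weights $w$. Then there are weights $\tilde{w} \geq 0$, vanishing on at least $m/4$ of the edges, such that for all $x: V \rightarrow \RR$,
$$ |\cE_{\tilde{w}}(x) - \cE_w(x)| \leq C_2 \, (n/m)^{1/p} \, \cE_w(x). $$
\label{prop_step}
\end{proposition}

\begin{proof} Let $f(x) \in \RR^E$ be the vector whose coordinate at $e = \{u,v\}$ is $w_e |x(u) - x(v)|^p$. Let $\cK$ be the convex hull of the compact set $\{ f(x) \, ; \, \cE_w(x) \leq m \}$. Any $Z \in \cK$ is a finite convex combination $\sum_j t_j f(x_j)$. With $X = (t_j^{1/p} x_j)_j$ we thus have
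$$ Z_e = w_e \| X(u) - X(v) \|_p^p \quad \text{ for } e = \{u,v\}, \qquad \text{and} \qquad \sum_e Z_e \leq m. $$
The positive integers $a_e = \lfloor Z_e \rfloor + 1$ have sum at most $2m$, so there are at most $\binom{2m}{m} \leq 4^m$ possibilities for the vector $(a_e)$.

Fix one of these vectors, and let $d$ be the path metric on $V$ in which the edge $e$ has length $(a_e / w_e)^{1/p}$. For every $Z$ giving rise to $(a_e)$, the map $X$ is $1$-Lipschitz with respect to $d$, and
$$ Z_e = \mu_e \Phi_X(u,v), \qquad \text{where} \quad \mu_e = w_e \, d(u,v)^p \leq a_e. $$
Apply Theorem \ref{thm_entropy} with $\eps = (n/m)^{1/p}$ and with the probability measure proportional to $(\mu_e)$. Since $\sum_e \mu_e \leq 2m$, these vectors $Z$ are covered by $e^{Cm}$ balls of radius $2 \eps m$ in the $\ell_1$-norm.

Taking the union over $(a_e)$, we see that $D = \cK - \cK$ is covered by $e^{C_0 m}$ balls of radius $4 \eps m$. Let $\sigma$ be given by Lemma \ref{lem_color}, and set $\tilde{w}_e = (1 + \sigma_e) w_e$. As $0 \in \cK$, we have $\cK \subseteq D$. Hence, if $\cE_w(x) = m$,
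$$ |\cE_{\tilde{w}}(x) - \cE_w(x)| = |\langle \sigma, f(x) \rangle| \leq C_2 \eps m. $$
The proposition follows by homogeneity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}, part 1] By treating each connected component separately we may assume that the graph is connected. Let $K \geq 1$. As long as the number $m_j$ of edges of positive weight exceeds $K n$, apply Proposition \ref{prop_step} to these edges. Then $m_{j+1} \leq 3 m_j / 4$, and the relative errors $\eps_j = C_2 (n/m_j)^{1/p}$ of the successive steps satisfy
$$ \sum_j \eps_j \leq C_2 K^{-1/p} \sum_{\ell \geq 0} (3/4)^{\ell/p}. $$
For $K = C / \eps^p$ with $C$ large enough, this is at most $\eps/2$. In particular each $\eps_j$ is less than one, so the graph remains connected throughout the process. Finally, $\prod_j (1 - \eps_j) \geq 1 - \eps$ and $\prod_j (1 + \eps_j) \leq e^{\eps/2} \leq 1 + \eps$. The resulting weights satisfy (\ref{eq_sparse}), and at most $K n$ of them are positive.
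\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}, part 2] Let $w \equiv 1$ on the complete graph and let $\tilde{w}$ be an $\eps$-sparsifier. Fix a vertex $u$, let $\Gamma$ be the set of its neighbors in the sparsifier, and write $k = |\Gamma|$. Testing (\ref{eq_sparse}) on the indicator function $1_u$ gives
$$ \sum_{v \in \Gamma} \tilde{w}_{\{u,v\}} \geq \frac{n-1}{2}, $$
and in particular $k \geq 1$. Assume that $k \leq (n-1)/4$. Set $t = k^{-1/p}$ and $x^{\pm} = 1_u \pm t \, 1_\Gamma$, and denote
$$ \Delta = (1+t)^p - (1-t)^p \geq 2 p t. $$
Edges that do not contain $u$ contribute equally to the energies of $x^+$ and $x^-$. Therefore
$$ \cE_{\tilde{w}}(x^-) - \cE_{\tilde{w}}(x^+) \geq \frac{n-1}{2} \Delta, \qquad \cE_w(x^-) - \cE_w(x^+) = k \Delta \leq \frac{n-1}{4} \Delta. $$
Also $\cE_w(x^+) \leq (n-1)(1 + k t^p) = 2(n-1)$. By (\ref{eq_sparse}),
$$ \frac{n-1}{2} \Delta \leq (1 + \eps) \cE_w(x^-) - (1 - \eps) \cE_w(x^+) \leq 4 \eps (n-1) + \frac{3 (n-1)}{8} \Delta. $$
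Hence $2 p t \leq \Delta \leq 32 \eps$, that is, $k \geq (p / (16 \eps))^p$. Every vertex thus has at least $\min \{ (n-1)/4, (p/(16\eps))^p \}$ neighbors, and we conclude by summing over the vertices.
\end{proof}

\bigskip
\noindent {\it Remarks.}\nopagebreak
\begin{enumerate}
\item By integration, (\ref{eq_sparse}) extends to functions with values in $L^p$. As noted in \cite{N}, a sparsifier for the exponent $p$ is therefore also a sparsifier for every exponent $0 < q < p$. Indeed, $|a-b|^q$ is a constant multiple of
$$ \int_0^\infty \int_0^{2 \pi} |\cos(\theta + t a) - \cos(\theta + t b)|^p \, d \theta \, \frac{dt}{t^{1+q}}. $$
Thus a single reweighted subgraph with $C_p n / \eps^p$ edges preserves all cuts and all $q$-energies with $q \leq p$.
\item Our proof establishes existence only, and we do not know whether these sparsifiers can be found in polynomial time. We have not determined the best dependence on $p$ either. The second part of Theorem \ref{thm_main} forces $C_p \geq (p/16)^p / 2$, while the constant given by our argument is much larger and tends to infinity as $p \rightarrow 2$.
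\end{enumerate}

\end{document}
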